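# A computational–statistical gap for Gaussian sparse recovery from worst-case lattice problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $y=X\beta+\sigma w$, where $X$ is an $n\times p$ standard Gaussian matrix and $\beta$ is $k$-sparse. When the noise is polynomially small, exhaustive search finds the support from $2k$ measurements, while the Lasso needs about $2k\log p$. We prove that a gap is unavoidable if Learning With Errors (LWE) is hard. With fewer than $(2-o(1))\,k\log(p/k)/\log k$ measurements, no polynomial-time algorithm finds any constant fraction of the support. For $k=p^\theta$ this follows from the worst-case quantum hardness of approximating shortest lattice vectors within polynomial factors. Under subexponential hardness of LWE it extends to polylogarithmic $k$, where the Lasso is therefore optimal up to a factor $O(\log\log p)$. We also treat detection, noiseless finite-precision measurements and non-Gaussian designs. A second reduction, from a sparse PCA conjecture, gives the Lasso's constant 2 as $\theta\to0$.

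## 1. The problem and previous work

Throughout, $p\to\infty$, $k=o(p)$, logarithms are natural, and
$$\lambda=\log(p/k),\qquad H=k\lambda\sim\log\binom pk .$$
Note that $H\to\infty$, $k=o(H)$ and $H\le p$.

In the **planted model** $P$, the matrix $X\in\mathbb R^{n\times p}$ has i.i.d. $\mathcal N(0,1)$ entries, $S$ is a uniform $k$-subset of $[p]$, and
$$y=X\beta+\sigma w,\qquad \beta=\mathbf 1_S,\qquad w\sim\mathcal N(0,I_n).$$
In the **null model** $P_0$, the vector $y\sim\mathcal N(0,(k+\sigma^2)I_n)$ is independent of $X$. A lower bound for $P$ applies to any method meant for all $k$-sparse signals with nonzero entries of magnitude at least 1.

**Statistical limits.** These were studied in [1, 2, 3, 4]. Rahnama Rad [3, Lemma 6] shows that exhaustive least squares selects a given support with $d$ wrong indices with probability at most
$$e^{d/2}\big(1+(3-2\sqrt2)\,d/\sigma^2\big)^{-(n-k)/2}.$$
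Its error probability is therefore at most $e^{k/2}\binom pk(6\sigma^2)^{(n-k)/2}$. So, when $\sigma\to0$,
$$n\ge k+\frac{2H}{\log(1/\sigma)}\quad\text{suffices for exact recovery.}\tag{1}$$
In particular, $n=2k$ suffices at $\sigma=p^{-2}$.

**Efficient algorithms.** The Lasso recovers the support from about $2k\log p$ measurements, and this threshold does not improve as $\sigma\to0$ [5]. Lattice reduction does better for discrete signals, but its guarantees need exponentially small noise and very high precision [6].

**Evidence that the gap is inherent.** The best previous results are of three kinds.

- *Restricted algorithms.* For the model above, there is an overlap gap property [7] and there are sharp low-degree lower bounds [8].
- *Other designs.* Reductions give hardness for a specially constructed design [9], for correlated Gaussian designs under a sparse PCA conjecture [10, 11], and for ill-conditioned designs under lattice assumptions [12].
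- *Unidentifiable instances.* Gupte, Vafa and Vaikuntanathan [12] also prove lattice-based hardness of finding a good fit for an isotropic Gaussian design augmented with $k$ fixed rows. That result is in the regime with many solutions, where the support cannot be identified. They ask for a more robust hard distribution of identifiable instances.

To my knowledge, no reduction from a standard assumption was known to give a gap for the i.i.d. Gaussian design in the identifiable regime. We give one.

## 2. Results

An algorithm **$\varepsilon$-recovers** if it outputs a set $\hat S$ with $|\hat S|\le k$ and $\mathbb E|\hat S\cap S|\ge\varepsilon k$. It **$\varepsilon$-detects** if its acceptance probability under $P$ exceeds that under $P_0$ by at least $\varepsilon$.

The problem $\mathrm{LWE}(\ell,q,\alpha)$ with $n$ samples [13] is to distinguish
$$(A,\ At/q+\eta \bmod \mathbb Z^n)\qquad\text{from}\qquad(A,u).$$
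Here $A\in\mathbb Z_q^{n\times\ell}$, $t\in\mathbb Z_q^\ell$ and $u\in\mathbb R^n/\mathbb Z^n$ are uniform, and $\eta\sim\mathcal N(0,\alpha^2I_n)$. As usual in reductions between continuous distributions, we treat real arithmetic and one-dimensional sampling as exact. All parameter sequences are efficiently computable.

Define
$$n_*=\frac{2H}{\log(k\log H)}.$$
If $k\ge\log p$, then $n_*\sim 2k\log(p/k)/\log k$.

**Theorem 1 (main theorem).** Fix $\delta,\varepsilon,c\in(0,1)$. Suppose that
$$n\le(1-\delta)n_*,\qquad \ell\log q=o(H),\qquad 0<\alpha\le\min(1,\sigma)/H .$$
Suppose also that an algorithm running in time $T$ either

1. $\varepsilon$-recovers, or
2. $\varepsilon$-detects, with $k\le p^{1/2-c}$.

Then, for large $p$, $\mathrm{LWE}(\ell,q,\alpha)$ with at most $H$ samples can be distinguished with advantage $\varepsilon/(10p)$ in time $\mathrm{poly}(p,T)$.

Define the *cost* of a distinguisher as the maximum of its running time and its inverse advantage. We use three customary assumptions, each understood to hold against circuits for all large $\ell$.

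- **Polynomial LWE.** For each fixed integer $a\ge1$, $\mathrm{LWE}(\ell,\ell^{a+1},\ell^{-a})$ requires cost $\ell^{\omega(1)}$.
- **Subexponential LWE.** For some $b\in(0,1/2)$, LWE with $\alpha=2^{-\lceil\ell^b\rceil}$ and $q=\ell/\alpha$ requires cost $2^{\ell^b}$.
- **Exponential LWE.** For each fixed integer $a\ge1$, $\mathrm{LWE}(\ell,\ell^{a+1},\ell^{-a})$ requires cost $2^{\Omega(\ell)}$.

We also use the worst-case reduction of [13, 14]. If $\alpha=o(1)$ and $\alpha q\ge2\sqrt\ell$, a polynomial-cost algorithm for LWE gives polynomial-time quantum algorithms for the lattice problems GapSVP and SIVP, with approximation factor $\tilde O(\ell/\alpha)$, on every $\ell$-dimensional lattice.

**Corollary 2.** Fix $C>0$ and $\delta,\varepsilon\in(0,1)$, and let $n\le(1-\delta)n_*$.

**(a)** Let $k=\lfloor p^\theta\rfloor$ with $0<\theta<1$, and let $\sigma\ge p^{-C}$. Under polynomial LWE, no polynomial-time algorithm $\varepsilon$-recovers. Such an algorithm would give polynomial-time quantum algorithms for worst-case GapSVP and SIVP within polynomial factors.

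**(b)** Let $k\ge(\log p)^{4/b}$ and $\sigma\ge p^{-C}$. Under subexponential LWE, no polynomial-time algorithm $\varepsilon$-recovers.

**(c)** Let $k/\log\log p\to\infty$ and $\sigma\ge H^{-C}$. Under exponential LWE, no algorithm running in time $\exp(o(H/\log H))$ $\varepsilon$-recovers. This includes all polynomial-time algorithms. Exhaustive search takes time $\exp((1+o(1))H)$.

The same statements hold for detection when $k\le p^{1/2-c}$.

Combining this with (1) gives the following gaps. In the second row, $B$ is a large constant.

| $k$ | $\sigma$ | Enough for exhaustive search | Necessary in polynomial time | LWE assumption |
|---|---|---|---|---|
| $p^\theta$, $\theta<1/2$ | $p^{-2}$ | $2k$ | $(2/\theta-2-o(1))\,k$ | polynomial |
| $(\log p)^B$ | $p^{-2}$ | $2k$ | $\Omega(k\log p/\log\log p)$ | subexponential |
| $(\log\log p)^2$ | $1/H$ | $O(k\log p/\log\log p)$ | $\Omega(k\log p/\log\log\log p)$ | exponential |

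The hardness persists without noise and without Gaussian entries.

**Theorem 3 (noiseless measurements, general designs).** Fix $\varepsilon\in(0,1)$ and an efficiently computable density $f$ on $\mathbb R$ with bounded variation and finite first moment. Let $\tilde X$ have i.i.d. entries drawn from $f$ and rounded to the nearest multiple of $\tau\in(0,1]$. Let $y=\tilde X\mathbf 1_S$ exactly. Suppose that
$$n\le\frac{\varepsilon H}{20\log H},\qquad \ell\log q=o(H),\qquad 0<\alpha\le\tau .$$
If a time-$T$ algorithm $\varepsilon$-recovers from $(\tilde X,y)$, then the conclusion of Theorem 1 holds.

Here two fixed supports give the same $y$ with probability $O(\tau)^n$. So the support is identifiable once $\tau\to0$ and $n\ge2H/\log(1/\tau)$.

Theorem 1 leaves a factor of about $\log k$ to the Lasso. The last result removes it under a less standard assumption. Let $\mathrm{NS}(n,k,\sigma)$ be the following *negative-spike sparse PCA* problem. Put $d=k^3$ and let $v$ be the indicator of a uniform $k$-subset of $[d]$. The task is to distinguish $n$ samples from $\mathcal N(0,I_d-vv^\top/(k+\sigma^2))$ from $n$ samples from $\mathcal N(0,I_d)$.

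**Theorem 4 (the constant 2).** Fix $\theta\in(0,1/6)$ and $\delta\in(0,1)$. Let $k=\lfloor p^\theta\rfloor$, $0<\sigma^2\le k$ and
$$n\le(1-\delta)\,(1-\sqrt{6\theta})^2\cdot2(k+\sigma^2)\log p .$$
There is a polynomial-time map sending the two hypotheses of $\mathrm{NS}(n,k,\sigma)$ to within total variation $o(1)$ of $P$ and $P_0$, respectively. Hence, if no polynomial-time algorithm has constant advantage for NS with $O(k\log k)$ samples, then none $\varepsilon$-detects or $\varepsilon$-recovers, for any fixed $\varepsilon>0$.

For bounded $\sigma$, this matches the Lasso threshold up to a factor tending to 1 as $\theta\to0$. Negative-spike sparse PCA is conjectured to be hard up to $k^{2-o(1)}$ samples [10, 11]. We need far fewer samples, but we need the version with a nonnegative spike.

**Method.** LWE lets us replace $X$, undetectably, by a matrix whose columns lie very close to a coarse lattice. A sum of $k$ such columns carries only about $\frac12\log k$ nats per measurement, however small $\sigma$ is. A second-moment argument then shows that it reveals almost nothing about $S$.

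Replacing a matrix by a "lossy" one is an idea from cryptography [15, 16]. Gaussian smoothing on lattices is from [17], and passing from uniform to Gaussian samples appears in [18, 19]. The truncated second moment follows the approach of [4], and the posterior bound is a form of the planting trick [20].

## 3. From LWE to Gaussian matrices

Sections 3–5 use the hypotheses of Theorem 1. An algorithm can discard rows, so we may take $n=\lfloor(1-\delta)n_*\rfloor$. Then
$$n\to\infty,\qquad n=o(H),\qquad \tfrac n2\log(k\log H)\le(1-\delta)H.\tag{2}$$
Let $\varphi_s$ be the density of $\mathcal N(0,s^2I_n)$, and set
$$\gamma^2=\log H,\qquad g^2=\gamma^2+\alpha^2\le2\log H,\qquad \xi=H^{-4}.$$
We write $e^{\pm\xi}$ for a number in $[e^{-\xi},e^{\xi}]$.

Let $\Lambda\supseteq\mathbb Z^n$ be a lattice with index $Q=[\Lambda:\mathbb Z^n]$. Let $\mu$ be $1/Q$ times counting measure on $\Lambda$. Let $D_\Lambda$ be the probability distribution on $\Lambda$ proportional to $\varphi_g$.

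**Lemma 5 (smoothing).** For every such $\Lambda$, every $m\in\mathbb R^n$ and every $s^2\ge\gamma^2/3$,
$$\int\varphi_s(z-m)\,d\mu(z)=e^{\pm\xi}.$$

*Proof.* By Poisson summation, the one-dimensional Gaussian density summed over $u+\mathbb Z$ equals
$$1+2\sum_{j\ge1}e^{-2\pi^2s^2j^2}\cos(2\pi ju).$$
This is within $3H^{-6}$ of 1. Multiply over the $n\le H$ coordinates, and average over the $Q$ cosets of $\mathbb Z^n$ in $\Lambda$. ∎

**The lift.** Given $u\in\mathbb R^n/\mathbb Z^n$, output each $x\in u+\mathbb Z^n$ with probability $e^{-\xi}\varphi_\gamma(x)$, and reject with the remaining probability. By Lemma 5 for $\mathbb Z^n$, this is well defined, and it rejects with probability at most $2\xi$ for every $u$. It is efficient because the weights factor over coordinates.

**Lemma 6.** Condition on the lift not rejecting.

(i) If $u$ is uniform, then $x\sim\mathcal N(0,\gamma^2I_n)$.

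(ii) Fix $A$ and let $u=At/q+\eta \bmod\mathbb Z^n$ as in LWE. Put $\Lambda=\mathbb Z^n+q^{-1}A\mathbb Z^\ell$, which has $Q\le q^\ell$. Then $x=z+\eta$, where
$$z\sim D_\Lambda,\qquad \mathbb E\eta=0,\qquad \mathbb E\|\eta\|^2\le2n\alpha^2 .$$

*Proof.* In (i), the output has Lebesgue density proportional to $\varphi_\gamma$.

In (ii), $At/q$ is uniform on $\Lambda/\mathbb Z^n$, since it is the image of $t$ under a surjective homomorphism. So $z=x-\eta$ lies in $\Lambda$, and the accepted pair $(z,\eta)$ has density proportional to
$$\varphi_\alpha(\eta)\,\varphi_\gamma(z+\eta)$$
with respect to $\mu\times$ Lebesgue measure. Integrating out $\eta$ gives $\varphi_g(z)$. The density is invariant under $(z,\eta)\mapsto(-z,-\eta)$, so $\mathbb E\eta=0$. Finally, conditioning on an event of probability at least $1/2$ at most doubles $\mathbb E\|\eta\|^2$. ∎

## 4. Sparse sums of lattice Gaussians hide their support

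Let $Z$ have i.i.d. columns $Z_1,\dots,Z_p\sim D_\Lambda$, independent of $S$. Write $Y_U=\sum_{i\in U}Z_i$ and $Y=Y_S$. The next proposition uses no computational assumption.

**Proposition 7.** The following hold uniformly over lattices $\Lambda\supseteq\mathbb Z^n$ with $Q\le q^\ell$.

(i) Every randomized function $\hat S$ of $(Z,Y)$ with $|\hat S|\le k$ satisfies $\mathbb E|\hat S\cap S|=o(k)$.

(ii) If $k\le p^{1/2-c}$, then $(Z,Y)$ is within total variation $o(1)$ of $(Z,Y')$, where $Y'$ has the law of $Y$ and is independent of $Z$.

### Step 1: the law of a sum

Let $f_j$ be the $\mu$-density of a sum of $j$ columns. Lemma 5 gives $f_1=e^{\pm\xi}\varphi_g$. Also
$$f_{j+1}(y)=\int f_j(z)f_1(y-z)\,d\mu(z).$$
As a function of $z$, the product $\varphi_{g\sqrt j}(z)\varphi_g(y-z)$ is a multiple of a Gaussian density with variance at least $g^2/2$. By Lemma 5, its $\mu$-integral equals its Lebesgue integral times $e^{\pm\xi}$. By induction,
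$$f_j=e^{\pm2j\xi}\varphi_{g\sqrt j}=(1+o(1))\,\varphi_{g\sqrt j}\qquad(1\le j\le k),\tag{3}$$
uniformly on $\Lambda$.

Put $v^2=kg^2$ and $G=\{y\in\Lambda:\|y\|^2\le2nv^2\}$. Outside $G$ we have $\varphi_v\le(2/e)^{n/2}\varphi_{\sqrt2v}$. So (3) and Lemma 5 give
$$\Pr(Y\notin G)=o(1).\tag{4}$$

### Step 2: collisions

Write $r(y)=\Pr(Y=y)$. For fixed $k$-sets $U,U'$ with $|U\cap U'|=j$, define
$$R_j=\sum_{y\in G}\frac{\Pr(Y_U=Y_{U'}=y)}{r(y)} .$$
By independence, $R_0=r(G)$. We claim that for $1\le j<k$ and $\rho=j/k$,
$$R_j\le2\min\big\{(1-\rho)^{-n},\ e^n(1-\rho)^{-n/2}\big\}.\tag{5}$$

Condition on the sum of the shared columns. The $\mu\times\mu$-density of $(Y_U,Y_{U'})$ at $(y,y)$ is
$$\int f_j(z)\,f_{k-j}(y-z)^2\,d\mu(z).$$
After substituting (3), the integrand is a multiple of a Gaussian density in $z$ with variance
$$g^2\Big(\frac1j+\frac2{k-j}\Big)^{-1}\ge\frac{g^2}3 .$$
By Lemma 5 we may replace $\mu$ by Lebesgue measure. Up to a factor $1+o(1)$, the result is the density at $(y,y)$ of two $\mathcal N(0,v^2I_n)$ vectors with correlation $\rho$, namely
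$$(2\pi v^2)^{-n}(1-\rho^2)^{-n/2}\exp\Big(-\frac{\|y\|^2}{v^2(1+\rho)}\Big).$$
Dividing by $f_k(y)$ gives $R_j=(1+o(1))\int_GK\,d\mu$, where
$$K(y)=(1-\rho^2)^{-n/2}\exp\Big(\frac{\rho\|y\|^2}{(1+\rho)v^2}\Big)\varphi_v(y)=(1-\rho)^{-n}\,\varphi_{v\sqrt{(1+\rho)/(1-\rho)}}(y).$$
The second expression and Lemma 5 give the first bound in (5). On $G$, the exponential factor in the first expression is at most $e^n$. This gives the second bound.

For $j=k$ we have $R_k=|G|$. Since $\varphi_v\ge(2\pi v^2)^{-n/2}e^{-n}$ on $G$, Lemma 5 and (2) give
$$\log R_k\le\log Q+\tfrac n2\log(kg^2)+O(n)\le(1-\delta)H+o(H).\tag{6}$$

### Step 3: summing over overlaps

Let $\pi_j$ be the probability that two independent uniform $k$-sets share exactly $j$ elements. A union bound gives $\pi_j\le\binom kje^{-j\lambda}$.

*Large overlaps.* For $k/2<j<k$, convexity on $[0,k-1]$ gives
$$\log\frac k{k-j}\le\frac{j\log k}{k-1}\le\frac jk\log k+1 .$$
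Together with (2), (5) and (6), this shows that $\log R_j\le(1-\delta)j\lambda+o(H)$, uniformly over $k/2<j\le k$. Hence
$$\sum_{j>k/2}\pi_jR_j\le2^ke^{-\delta H/2+o(H)}=o(1).$$

*Small overlaps.* For $1\le j\le k/2$, (5) gives $R_j\le2e^{2nj/k}$. Since $n/k=o(\lambda)$,
$$\pi_jR_j\le2\binom kjh^j,\qquad\text{where } h=e^{-\lambda+2n/k}=e^{-(1-o(1))\lambda}.$$
For fixed $\kappa>0$, the terms with $j\ge\kappa k$ sum to at most $2^{k+1}h^{\kappa k}=o(1)$. If $k\le p^{1/2-c}$, then $kh\to0$, and all these terms sum to at most $2(e^{kh}-1)=o(1)$.

We have shown that
$$\sum_{j\ge\kappa k}\pi_jR_j=o(1)\quad\text{for every fixed }\kappa>0,\tag{7}$$
$$\sum_{j\ge1}\pi_jR_j=o(1)\quad\text{if }k\le p^{1/2-c}.\tag{8}$$

### Step 4: proof of (i)

Write $r_Z(y)=\Pr(Y=y\mid Z)$. Let $S^*$ be a fresh sample from the posterior of $S$ given $(Z,Y)$. Then
$$\Pr(S=U,\ S^*=U'\mid Z)=\binom pk^{-2}\,\frac{\mathbf 1\{Y_U=Y_{U'}\}}{r_Z(Y_U)} .$$
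For fixed $\omega>0$,
$$\Pr\big(r_Z(Y)<\omega r(Y)\big)\le\sum_y\omega r(y)=\omega.$$
Outside this event, the denominator above is at least $\omega r(Y_U)$. Averaging over $Z$ gives
$$\Pr(|S\cap S^*|\ge\kappa k)\le\Pr(Y\notin G)+\omega+\omega^{-1}\sum_{j\ge\kappa k}\pi_jR_j .$$
By (4) and (7), this is $\omega+o(1)$. Since $\omega$ and $\kappa$ are arbitrary, $\mathbb E|S\cap S^*|=o(k)$.

Let $m=\mathbb E[\mathbf 1_S\mid Z,Y]$. Then $\mathbb E\|m\|^2=\mathbb E|S\cap S^*|$, so
$$\mathbb E|\hat S\cap S|=\mathbb E\langle\mathbf 1_{\hat S},m\rangle\le\sqrt{k\,\mathbb E\|m\|^2}=o(k).$$

### Step 5: proof of (ii)

Using $\mathbb Er_Z=r$, $R_0=r(G)$ and (8),
$$\mathbb E\sum_{y\in G}\frac{(r_Z(y)-r(y))^2}{r(y)}=\sum_{j\ge0}\pi_jR_j-r(G)\le\sum_{j\ge1}\pi_jR_j=o(1).$$
By Cauchy–Schwarz, $\mathbb E\sum_{y\in G}|r_Z(y)-r(y)|=o(1)$. The corresponding sum outside $G$ has expectation at most $2\Pr(Y\notin G)=o(1)$. This proves Proposition 7. ∎

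## 5. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** We first distinguish two distributions of $(A,u_1,\dots,u_{3p})$.

- In the *uniform case*, the $u_i$ are independent and uniform.
- In the *LWE case*, $u_i=At_i/q+\eta_i \bmod \mathbb Z^n$, with independent secrets $t_i$ and errors $\eta_i$.

Lift every $u_i$. By Markov's inequality, at least $p+k$ lifts are accepted with probability at least $1-6\xi$. If fewer are accepted, output 0. Given $A$ and the pattern of acceptances, the accepted outputs are i.i.d.

Divide the accepted outputs by $\gamma$. Let the first $p$ be the columns of $X$, and call the next $k$ of them $x'_1,\dots,x'_k$. Draw $S$ and $w$, and set
$$y=X\mathbf 1_S+\sigma w,\qquad y'=\sum_{i\le k}x'_i+\sigma w .$$

*Uniform case.* By Lemma 6(i), $(X,y)\sim P$ and $(X,y')\sim P_0$ exactly.

*LWE case.* Fix $A$. By Lemma 6(ii), $X=(Z+E)/\gamma$, where $Z$ is as in Section 4. The columns of $E$ are independent and centered, so $\mathbb E\|E\mathbf 1_S\|^2\le2nk\alpha^2$.

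Shifting $\mathcal N(0,\sigma^2I_n)$ by a vector $\Delta$ changes it by at most $\|\Delta\|/\sigma$ in total variation. So replacing $y$ by $Y/\gamma+\sigma w$ changes the law of $(S,X,y)$ by at most
$$\frac{\sqrt{2nk}\,\alpha}{\gamma\sigma}\le\frac{\sqrt{2nk}}H=o(1).$$
In the same way we may replace $y'$ by $Y'/\gamma+\sigma w$, with $Y'$ as in Proposition 7.

After these replacements, $(X,y)$ is obtained from $(Z,Y)$ by a random map that does not use $S$: draw $E$ from its conditional law given $Z$, and draw $w$. The same map sends $(Z,Y')$ to $(X,y')$. By Proposition 7, every estimator based on $(X,y)$ has expected overlap $o(k)$ with $S$. If $k\le p^{1/2-c}$, then $(X,y)$ and $(X,y')$ are also within total variation $o(1)$. These bounds are uniform in $A$.

*The distinguisher.* Given a recovery algorithm, run it on $(X,y)$ and accept with probability $|\hat S\cap S|/k$. The acceptance probability is at least $\varepsilon-o(1)$ in the uniform case, and is $o(1)$ in the LWE case.

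Given a detection algorithm, run it on $(X,y)$ or $(X,y')$ according to a fair coin, and accept if it identifies the coin. The acceptance probability is at least $\frac12+\frac\varepsilon2-o(1)$ in the uniform case, and is $\frac12+o(1)$ in the LWE case.

Either way, the advantage is at least $\varepsilon/2-o(1)$.

*Reduction to one secret.* Given an LWE challenge $(A,u)$, pick $i\in[3p]$ uniformly and set $u_i=u$. Generate the earlier vectors as LWE vectors with fresh secrets, and the later ones uniformly. The differences between consecutive hybrids telescope. So the advantage is at least $(\varepsilon/2-o(1))/(3p)\ge\varepsilon/(10p)$. ∎

**Proof of Corollary 2.** In each case we choose LWE parameters satisfying Theorem 1.

(a) Take $\ell=\lfloor\sqrt k\rfloor$, $\alpha=\ell^{-a}$ and $q=\ell^{a+1}$, with $a$ a constant so large that $\alpha\le p^{-C-1}$. Then $\ell\log q=o(k)$, and the distinguisher has cost $\mathrm{poly}(p)=\mathrm{poly}(\ell)$. As $p$ varies, $\ell$ takes every large integer value, so the worst-case reduction applies.

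(b) Take $\ell=\lfloor\sqrt k\rfloor$, with $\alpha$ and $q$ as in the assumption. Then $\ell^b\ge\frac12(\log p)^2$. Hence $\alpha\le p^{-C-1}$ and $\mathrm{poly}(p)<2^{\ell^b}$. Also $\ell\log q=O(\ell^{3/2})=o(k)$.

(c) The condition on $k$ gives $\log p=o(H/\log H)$. If also $\log T=o(H/\log H)$, choose $\ell\ge\sqrt H$ with $\log(pT)=o(\ell)$ and $\ell=o(H/\log H)$. Take $\alpha=\ell^{-a}$ and $q=\ell^{a+1}$ with a fixed $a\ge2C+2$. Theorem 1 gives a distinguisher of cost $2^{o(\ell)}$. ∎

## 6. Proof of Theorem 3

Condition $f$ on $[-p^3,p^3]$. By Markov's inequality, this changes the law of the design by $O(np/p^3)=o(1)$. The variation and first moment of $f$ stay bounded.

In this section put $\gamma=H^3$. Bounded variation gives the Riemann-sum estimate
$$\frac1\gamma\sum_{x\in I\cap(u+\mathbb Z)/\gamma}f(x)=\int_If+O(1/\gamma),\tag{9}$$
uniformly over real $u$ and intervals $I$.

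Use the lift of Section 3 with $\prod_{i\le n}\gamma^{-1}f(x_i/\gamma)$ in place of $\varphi_\gamma(x)$. By (9), it is well defined with some $\xi=O(H^{-2})$. Each coordinate has polynomially many possible values, so the lift is efficient.

Form $X$ as in Section 5, round it to $\tilde X$, draw $S$, and set $y=\tilde X\mathbf 1_S$. In the uniform case this is the required model, up to total variation $o(1)$.

In the LWE case, $\gamma X=Z+E$. The columns of $Z$ lie in $\Lambda$, and those of $E$ have mean squared norm at most $2n\alpha^2$. Two events hold with probability $1-o(1)$.

- All entries of $X$ in the columns indexed by $S$ have magnitude at most $H^3$. Indeed, by (9) and Markov's inequality, each of these $nk\le H^2$ entries fails with probability $O(H^{-3})$, whatever the input to the lift.
- $\|E\mathbf 1_S\|\le\gamma\tau$. Indeed, its expectation is at most $k\sqrt{2n}\,\alpha=o(\gamma\tau)$.

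On these events, $Y=Z\mathbf 1_S\in\Lambda$ satisfies $\|Y\|_\infty\le2H^7$, and $y\in\tau\mathbb Z^n$ satisfies $\|y-Y/\gamma\|_\infty\le2k\tau$. So $y$ lies in a set $\mathcal Y$ that is determined by $A$ and has size
$$|\mathcal Y|\le q^\ell(4H^7+1)^n(4k+1)^n\le q^\ell H^{9n}\le e^{0.45\,\varepsilon H+o(H)}.$$

Fix $A$, $\tilde X$ and the algorithm's coins, all of which are independent of $S$. The algorithm has at most $|\mathcal Y|$ possible outputs on inputs $y\in\mathcal Y$. Each of them meets $S$ in at least $\varepsilon k/2$ elements with probability at most $2^ke^{-\varepsilon H/2}$. A union bound gives
$$\mathbb E|\hat S\cap S|/k\le\varepsilon/2+o(1).$$
The recovery distinguisher of Section 5 therefore has advantage at least $\varepsilon/2-o(1)$. The same hybrid argument completes the proof. ∎

## 7. Proof of Theorem 4

Put $s^2=k+\sigma^2$. Under $P$, Gaussian conditioning shows that, given $S$ and $y$,
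$$X=m\beta^\top+W,\qquad m=y/s^2,\tag{10}$$
where $W$ has i.i.d. rows $\mathcal N(0,I_p-\beta\beta^\top/s^2)$. So we must add $m$ to the unknown planted columns of an NS instance. We add it to all $d$ columns, and then hide the unwanted shifts among new columns.

**A mixture decomposition.** Draw $y\sim\mathcal N(0,s^2I_n)$ and put $m=y/s^2$. Let
$$t=2\sqrt{\log d}\le\sqrt{6\theta}\,\sqrt{2\log p}.$$
Since $s^2\|m\|^2\sim\chi^2_n$, the bound on $n$ gives $\|m\|+t\le\sqrt{2\log p}$ with probability $1-o(1)$. Fix such a $y$. On this and the other exceptional event below, the map outputs anything.

Let $\nu_1$ be $\mathcal N(m,I_n)$ conditioned on $\langle x-m,m\rangle\le t\|m\|$. The excluded event has probability at most $e^{-t^2/2}=d^{-2}$. The density of $\nu_1$ with respect to $\mathcal N(0,I_n)$ is therefore at most
$$2\exp\big(\|m\|^2/2+t\|m\|\big)=2\exp\big((\|m\|+t)^2/2-t^2/2\big)\le2p/d^2 .$$
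Put $\pi=2d/p=o(1)$. Since $\pi\cdot2p/d^2\le1$, there is a probability measure $\nu_0$ with
$$\mathcal N(0,I_n)=\pi\nu_1+(1-\pi)\nu_0 .\tag{11}$$
It can be sampled by rejection from $\mathcal N(0,I_n)$, with acceptance probability $1-\pi$.

**The map.** Draw $N\sim\mathrm{Bin}(p,\pi)$. With probability $1-o(1)$, $N\ge d$. Output $y$ and the matrix with the following columns, in uniformly random order:

- the $d$ columns of the $n\times d$ input matrix, each shifted by $m$;
- $N-d$ fresh columns from $\mathcal N(m,I_n)$;
- $p-N$ fresh columns from $\nu_0$.

All non-planted columns of the first two kinds are i.i.d. $\mathcal N(m,I_n)$ and independent of the planted ones. Replacing their law by $\nu_1$ costs at most $\mathbb EN/d^2=o(1)$ in total variation.

**Null case.** By (11), the columns are now i.i.d. $\mathcal N(0,I_n)$ given $y$. This is $P_0$.

**Planted case.** The $k$ planted columns have the law prescribed by (10). Of the other $p-k$ columns, $N-k$ come from $\nu_1$ and the rest from $\nu_0$. By (11), it suffices to show that $N-k$ is close in total variation to $\mathrm{Bin}(p-k,\pi)$.

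Now $N-k$ is such a binomial plus an independent shift of magnitude at most $k$. By unimodality, a unit shift changes a binomial law in total variation by its largest atom, which here is $O(d^{-1/2})$. So the distance is $O(k/\sqrt d)=o(1)$.

**Recovery implies detection.** Run an $\varepsilon$-recovery algorithm to get $\hat S$. On $\lceil\log k\rceil$ further rows $(x_i,y_i)$, average $y_i\langle x_i,\mathbf 1_{\hat S}\rangle/k$. The conditional mean is $|\hat S\cap S|/k$ under $P$ and 0 under $P_0$. The conditional variance is $O(1/\log k)$, because $\sigma^2\le k$.

Under $P$, the overlap is at least $\varepsilon k/2$ with probability at least $\varepsilon/2$. So thresholding the average at $\varepsilon/4$ detects with advantage $\varepsilon/2-o(1)$. The extra rows are absorbed by halving $\delta$. ∎

## 8. What remains open

The lattice-based bound does not reach $2k\log(p/k)$. It loses a factor of about $\log k$, and it gives a gap only when the noise is small. Theorem 4 closes this factor, and covers constant noise, only under the NS assumption.

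The two results are related. By (10), rotating $y$ onto the first axis and deleting the first row turns $P$ and $P_0$ with $p=k^3$ into the two hypotheses of NS. So Corollary 2(a) proves, under polynomial LWE, that NS is hard with $(4-\delta)k$ samples for $\sigma\ge k^{-O(1)}$. Extending this to $O(k\log k)$ samples would base the Lasso's constant on worst-case lattice problems too.
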